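\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\BV}{\mathsf{BV}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\lip}{\mathsf{lip}}
\newcommand{\En}{\mathcal{E}}
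\DeclareMathOperator{\Hess}{\mathsf{Hess}}
\DeclareMathOperator{\Div}{\mathsf{div}}
\DeclareMathOperator{\supp}{\mathsf{supp}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Lipschitz regularity and approximation of area minimizers\\ on spaces with lower Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every minimizer of the area functional of bounded variation on an $\RCD(K,N)$ space is locally Lipschitz and satisfies the gradient estimate of Bombieri, De Giorgi and Miranda. No non-collapsing assumption is made. The main tool is a Sobolev inequality on graphs of bounded mean curvature. It follows that every area minimizer on a limit of $\RCD(K,N)$ spaces is locally a uniform limit of equi-Lipschitz minimizers on the approximating spaces. On $\RCD(0,N)$ spaces, entire minimizers with linear growth on one side are globally Lipschitz. For smooth manifolds this proves a conjecture of Colombo, Gama, Mari and Rigoli.
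\end{abstract}

\tableofcontents

\section*{Introduction}

The $\RCD(K,N)$ condition is a synthetic way of saying that a metric measure space $(\X,\sd,\m)$ is Riemannian, has Ricci curvature at least $K$ and has dimension at most $N$. In this paper $N$ is always finite. For a function $u$ of bounded variation on such a space, write $|Du|=|\nabla u|\m+|D^su|$ with $|D^su|\perp\m$. The area of $u$ over a Borel set $E$ is
\[
\A(u,E):=\int_E\sqrt{1+|\nabla u|^2}\,d\m+|D^su|(E),
\]
and $u$ is an area minimizer if no compactly supported perturbation decreases it.

Cucinotta \cite{C} proved that the heat flow approximates $\BV$ functions in area. From this he deduced a uniqueness theorem for minimizers, and the fact that minimizers on a limit space can be approximated by minimizers along a converging sequence of spaces. Both results assume that the minimizer lies in $\W^{1,1}$. He also obtained local Lipschitz regularity \cite[Theorem A.1]{C} under three restrictions: the minimizer lies in $\W^{1,1}$, the space is a non-collapsed limit of smooth manifolds, and minimal graphs over those manifolds are assumed to satisfy a mean value property, called (MVP). Our main result removes all three.

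\begin{customthm}{1}\label{T1}
Let $(\X,\sd,\m)$ be an $\RCD(K,N)$ space, let $\Omega\subset\X$ be open and let $u\in\BV_{loc}(\Omega)$ be an area minimizer. Then $u\in\Lip_{loc}(\Omega)$. Moreover, if $B_R(x)\subset\Omega$ and $M:=u(x)-\inf_{B_R(x)}u$, then
\begin{equation}\label{Emain}
\lip(u)(x)\le C\,\frac MR\,\exp\Big(C\,\frac MR\Big),
\end{equation}
where $C$ depends only on $N$ and on an upper bound for $\max\{-K,0\}R^2$.
\end{customthm}

In Euclidean space, \eqref{Emain} is the estimate of Bombieri, De Giorgi and Miranda \cite{BDM}. The exponential cannot be improved, even in the plane \cite{Finn}. Some hypothesis beyond doubling and a Poincar\'e inequality is needed, since under those alone minimizers may jump \cite{HKL}.

To our knowledge, \eqref{Emain} is new also for smooth manifolds. The local estimates obtained by the maximum principle in \cite{RSS,CGMR,LX} need information on the Hessian of the distance function, which a Ricci bound does not give. The constants in Ding's estimate \cite{D1} depend on a lower bound for the volume of balls. Under a Ricci bound alone, gradient estimates were known for positive entire solutions \cite{CMMR} and, when the Ricci curvature is non-negative, for entire solutions whose negative part grows linearly at a sufficiently small rate \cite{D2}. On $\RCD(K,N)$ spaces, Schulz and Violo \cite{SV} proved Lipschitz regularity for uniformly elliptic quasilinear equations. Their result on the minimal surface equation takes Lipschitz continuity as a hypothesis.

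The method of \cite{BDM} requires a Sobolev inequality on the graph, and proving one is the main step of this paper. To a locally Lipschitz function $u$ we associate
\begin{equation}\label{Enot}
W:=\sqrt{1+|\nabla u|^2},\quad V:=\frac{\nabla u}{W},\quad \sigma:=W\m,\quad
\Gamma(\phi,\psi):=\nabla\phi\cdot\nabla\psi-(V\cdot\nabla\phi)(V\cdot\nabla\psi),
\end{equation}
and we write $\Gamma(\psi):=\Gamma(\psi,\psi)$. On a manifold, $\sigma$ is the volume measure of the graph of $u$ and $\Gamma(\psi)$ is the squared gradient of $\psi$ along the graph.

\begin{customthm}{2}\label{T2}
Let $(\X,\sd,\m)$ be an $\RCD(K,N)$ space with $N>2$ and let $u$ be an area minimizer in $B_R(x)$. Then, with $C$ as in Theorem \ref{T1}, every $\psi\in\Lip_c(B_{R/2}(x))$ satisfies
\[
\Big(\int|\psi|^{\frac{2N}{N-2}}\,d\sigma\Big)^{\frac{N-2}{N}}\le \frac{C}{\m(B_R(x))^{2/N}}\int\big(R^2\,\Gamma(\psi)+\psi^2\big)\,d\sigma .
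\]
\end{customthm}

The starting point is an idea of Choi and Wang \cite{CW}. To bound the first eigenvalue of a closed minimal hypersurface in positive Ricci curvature, they extend an eigenfunction harmonically and apply Reilly's formula \cite{Re}. We extend a Dirichlet eigenfunction of a small subset of the graph by solving a penalized thin obstacle problem in $\X\times\R$. The Hessian term, which is discarded in \cite{CW}, then yields a Faber--Krahn inequality. Since no calculus on hypersurfaces is available, we replace the graph by a thin layer of its vertical translates. An $\sL^2$ Michael--Simon inequality in smooth manifolds of non-negative Ricci curvature is the subject of a very recent preprint of Deng \cite{Deng}. We have not compared the two arguments, and we claim no priority for Theorem \ref{T2} in that setting.

A first consequence of Theorem \ref{T1} is that the corollary of \cite[Theorem 4]{C} holds with no Sobolev assumption.

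\begin{customthm}{3}\label{T3}
Let $(\X,\sd,\m)$ be an $\RCD(K,N)$ space and let $\Omega\subsetneq\X$ be open. Two area minimizers in $\BV_{loc}(\Omega)$ that agree outside a compact subset of $\Omega$ coincide.
\end{customthm}

Next we strengthen the approximation theorem \cite[Theorem 5]{C}. That result applies to Sobolev minimizers and gives convergence in $\sL^1$ and in area along a subsequence. Below, $Z$ is a proper metric space realizing the pointed measured Gromov--Hausdorff (pmGH) convergence.

\begin{customthm}{4}\label{T4}
Let $(\X_i,\sd_i,\m_i,x_i)$ be $\RCD(K,N)$ spaces with pmGH limit $(\X,\sd,\m,x)$, let $u\in\BV_{loc}(B_r(x))$ be an area minimizer and let $0<s<r$. There are equi-Lipschitz area minimizers $u_i$ in $B_s(x_i)\subset\X_i$ such that $u_i(y_i)\to u(y)$ whenever $B_s(x_i)\ni y_i\to y$, and
\begin{equation}\label{EPsi}
\int_{B_s(x_i)}\Psi(\cdot,|\nabla u_i|)\,d\m_i\to\int_{B_s(x)}\Psi(\cdot,|\nabla u|)\,d\m
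\quad\text{for every }\Psi\in C(Z\times[0,\infty)).
\end{equation}
\end{customthm}

The Appendix contains the applications to entire minimizers.

\begin{customthm}{5}\label{T5}
Let $(\X,\sd,\m,x)$ be a non-compact $\RCD(0,N)$ space and let $u\in\BV_{loc}(\X)$ be an area minimizer with
\[
\beta:=\limsup_{\sd(x,y)\to\infty}\frac{\max\{-u(y),0\}}{\sd(x,y)}<\infty .
\]
Then $u$ is $C\beta e^{C\beta}$-Lipschitz on $\X$, with $C=C(N)$. In particular, $u$ is constant if $\beta=0$.
\end{customthm}

The case $\beta=0$ was known on smooth manifolds \cite{D2} and for positive Sobolev solutions on $\RCD(0,N)$ spaces \cite{C2}. Conditionally on (MVP), it was known for Sobolev minimizers on Ricci limits with Euclidean volume growth \cite[Theorem A.2]{C}. The case of arbitrary $\beta$ gives the following statement, which is \cite[Conjecture 3]{CGMR}.

\begin{corollary*}
Suppose that a complete manifold with non-negative Ricci curvature carries a non-constant entire solution of the minimal surface equation with at most linear growth on one side. Then each of its tangent cones at infinity splits off a line.
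\end{corollary*}

Our arguments need $N<\infty$, so they do not affect the $\RCD(K,\infty)$ statements of \cite{C}. They prove the half of (MVP) that concerns subharmonic functions (Remark \ref{Rmvp}). The other half is neither proved nor used.

\section{Preliminaries}

Throughout, $(\X,\sd,\m)$ is an $\RCD(K,N)$ space with $\supp\m=\X$. Since we may lower $K$ and raise $N$, we assume that $K=-\kappa\le0$ and $N>2$. We use the calculus of \cite{G} and the definition of $\BV$ by relaxation, as in \cite{C}. We write $\lip(g)$ for the pointwise Lipschitz constant, $P_t$ for the heat flow and $D(\Delta)$ for the domain of the Laplacian in $\sL^2$. We set $\|g\|^2_{\W^{1,2}}:=\int(g^2+|\nabla g|^2)\,d\m$.

\subsection{Properties of \texorpdfstring{$\RCD$}{RCD} spaces}

The space $\X$ is proper and geodesic. It satisfies the Bishop--Gromov inequality and a local Poincar\'e inequality \cite{Raj}. Hence spheres are negligible, the Rellich theorem holds \cite{HK}, and $|\nabla g|=\lip(g)$ a.e.\ for locally Lipschitz $g$ \cite{Ch}. We use the Sobolev-to-Lipschitz property \cite{AGS}, also in its local form: if $|\nabla g|\le L$ a.e.\ in $B_{2r}(x)$, then $g$ is $L$-Lipschitz in $B_r(x)$. By \cite{Sav},
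\begin{equation}\label{EBE}
|\nabla P_tg|\le e^{\kappa t}P_t|\nabla g|\qquad\text{for }g\in\W^{1,2}(\X).
\end{equation}

A test function is a bounded Lipschitz $g\in D(\Delta)$ with $\Delta g\in\W^{1,2}(\X)$. If $g\in\sL^2\cap\sL^\infty$ and $t>0$, then $P_tg$ is a test function. In particular, test functions are dense in $D(\Delta)$ for the graph norm. The following facts are proved in \cite[Section 3.3]{G}; for the assertion on $|\nabla h|$ see also \cite{DGP}.

\begin{proposition}\label{Pcalc}
\begin{enumerate}
\item If $h\in D(\Delta)$, then $|\nabla h|\in\W^{1,2}(\X)$, $|\nabla|\nabla h||\le|\Hess h|$, and
\[
\int|\Hess h|^2\,d\m\le\int\big((\Delta h)^2+\kappa|\nabla h|^2\big)\,d\m .
\]
\item If $g,h\in D(\Delta)$ are Lipschitz, then $\nabla g\cdot\nabla h\in\W^{1,2}(\X)$, with gradient $\Hess g(\nabla h)+\Hess h(\nabla g)$.
\item If $h$ is a test function, then
$\frac12\Delta|\nabla h|^2\ge\big(|\Hess h|^2+\nabla h\cdot\nabla\Delta h-\kappa|\nabla h|^2\big)\m$ as measures.
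\end{enumerate}
\end{proposition}

We need an integrated form of the last inequality for less regular functions.

\begin{lemma}\label{LBochner}
Let $v\in D(\Delta)\cap\sL^\infty(\X)$ and let $W,V$ be associated to $v$ by \eqref{Enot}. Then $W-1\in\W^{1,2}(\X)$ and $\nabla W=\Hess v(V)$. Moreover,
\begin{equation}\label{EB}
\int\Big(\phi\,\big(|\Hess v|^2-\kappa|\nabla v|^2\big)+W\nabla W\cdot\nabla\phi\Big)\,d\m\le\int\Delta v\,(\phi\,\Delta v+\nabla\phi\cdot\nabla v)\,d\m
\end{equation}
holds for $\phi\ge0$ in each of the following cases:
\begin{enumerate}
\item $v$ is Lipschitz and $\phi\in\W^{1,2}(\X)\cap\sL^\infty(\X)$;
\item $\phi=\phi_0(W)$, where $\phi_0\in C^1([1,\infty))$, $\phi_0(1)=0$ and $\phi_0'$ has compact support.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $v$ is a test function. The formula for $\nabla W$ is then the chain rule. Inequality \eqref{EB} follows by integrating item 3 of Proposition \ref{Pcalc} against $\phi$, first for $\phi\in\Lip_c(\X)$ and then by density.

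In general, let $v_t:=P_tv$, with associated $W_t,V_t$. As $t\to0$, the gradients, Laplacians and Hessians of $v_t$ converge in $\sL^2$ to those of $v$. Since $|V_t|\le1$, it follows that $W_t-1\to W-1$ in $\W^{1,2}$ and that $\nabla W=\Hess v(V)$. In case 1 the gradients $\nabla v_t$ are uniformly bounded by \eqref{EBE}, and we pass to the limit with $\phi$ fixed. In case 2 we use $\phi_t:=\phi_0(W_t)$. The terms containing $\nabla\phi_t$ are $W_t\phi_0'(W_t)|\Hess v_t(V_t)|^2$ and $W_t\phi_0'(W_t)\,\Delta v_t\,\Hess v_t(V_t,V_t)$. As $\phi_0(W_t)$ and $W_t\phi_0'(W_t)$ are uniformly bounded, every term converges in $\sL^1$.
\end{proof}

Let $\Y:=\X\times\R$, with the product distance and the product measure $\m_\times$. This is an $\RCD(-\kappa,N+1)$ space \cite{EKS}. By tensorization \cite{AGS,APS}, almost all slices of a function $g\in\W^{1,2}(\Y)$ are Sobolev, and
\begin{equation}\label{Etens}
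|\nabla g|^2=|\nabla_\X g|^2+(\partial_tg)^2 .
\end{equation}
If $\m(B_4(x))=1$, then
\begin{equation}\label{Eamb}
\|g\|_{\sL^{2(N+1)/(N-1)}(B_4(x)\times\R)}\le C(\kappa,N)\,\|g\|_{\W^{1,2}(\Y)} .
\end{equation}
To see this, sum the Sobolev--Poincar\'e inequalities \cite[Theorem 5.1]{HK} over the balls of radius $5$ centered at $(x,k)$, $k\in\mathbb Z$. These balls cover $B_4(x)\times\R$ and have measure comparable to $1$, and any fixed dilates of them have bounded overlap.

\subsection{Area minimizers}

\begin{definition}
Let $\Omega\subset\X$ be open. A function $u\in\BV_{loc}(\Omega)$ is an area minimizer if $\A(u,\Omega')\le\A(f,\Omega')$ whenever $\Omega'\subset\subset\Omega$ is open and $f\in\BV(\Omega')$ agrees with $u$ outside a compact subset of $\Omega'$.
\end{definition}

The three items below come from Theorem 1, Theorem 3 and Proposition 2.7 of \cite{C}, respectively. The last one rests on \cite{HKL}.

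\begin{thm}\label{TC}
Let $E\subset\X$ be open and bounded.
\begin{enumerate}
\item If $u\in\BV(\X)\cap\sL^\infty(\X)$ and $|D^su|(\partial E)=0$, then $\A(P_tu,E)\to\A(u,E)$ as $t\to0$.
\item If $v_k\in\Lip(E)$ converge to $v$ in $\sL^1(E)$ with bounded areas, then $v\in\BV(E)$ and $\A(v,E)\le\liminf_k\A(v_k,E)$.
\item Area minimizers are locally bounded.
\end{enumerate}
\end{thm}

The next result is used only in Section \ref{Sapprox}. Its first item is \cite[Theorem 5]{C} and its second is \cite[Proposition 3.6]{ABS}. Here $g_i\to g$ in $\sL^1$ means that $\int|g_i|\,d\m_i\to\int|g|\,d\m$ and $\operatorname{sgn}(g_i)|g_i|^{1/2}\m_i\rightharpoonup\operatorname{sgn}(g)|g|^{1/2}\m$. Balls of $Z$ are denoted by $B^Z$.

\begin{thm}\label{TC5}
Let the $\RCD(K,N)$ spaces $(\X_i,\sd_i,\m_i,x_i)$ converge to $(\X,\sd,\m,x)$ in $Z$.
\begin{enumerate}
\item Let $B_r(x)\neq\X$, let $u\in\W^{1,1}(B_r(x))$ be an area minimizer and let $s<r$. Along a subsequence, there are area minimizers $u_i$ in $B^Z_s(x)\cap\X_i$ such that $u_i1_{B^Z_s(x)}\to u1_{B^Z_s(x)}$ in $\sL^1$ and $\A(u_i,B_s^Z(x)\cap\X_i)\to\A(u,B_s(x))$.
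\item If $g_i\in\BV(\X_i)$ are uniformly bounded and converge in $\sL^1$ to $g\in\BV(\X)$, then $|Dg|(U)\le\liminf_i|Dg_i|(U)$ for every open $U\subset Z$.
\end{enumerate}
\end{thm}

\section{A Sobolev inequality on graphs of bounded mean curvature}\label{Ssob}

In this section and the next we fix $x\in\X$, write $B_r:=B_r(x)$ and normalize the measure so that $\m(B_4)=1$. Constants $C$ depend only on $\kappa$ and $N$. We work with the following class of functions.

\begin{definition}
A function $v$ on $\X$ is \emph{regular} if it is bounded, Lipschitz, belongs to $D(\Delta)$, and its mean curvature $H:=\Div V$ belongs to $\W^{1,2}(\X)\cap\sL^\infty(\X)$. It is \emph{admissible} at $x$ if in addition
\[
|H|\le1\quad\text{and}\quad\nabla H\cdot\nabla v\ge0\qquad\text{a.e.\ in }B_4 .
\]
\end{definition}

Fix an admissible $v$, with $W,V,\sigma,\Gamma$ as in \eqref{Enot}. No constant $C$ will depend on the Lipschitz constant of $v$. Note that
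\begin{equation}\label{Eell}
W^{-2}|\nabla\psi|^2\le\Gamma(\psi)\le|\nabla\psi|^2,\qquad\Gamma(v)\le1 .
\end{equation}
Let $\eta:\X\to[0,1]$ be $1$-Lipschitz, equal to $1$ in $B_3$ and to $0$ outside $B_4$.

Functions on $\X$ are also regarded as functions on $\Y$. On $\Y$ we define
\[
F(y,t):=t-v(y),\qquad\nu:=\frac{\nabla F}{W},\qquad
\Gamma_\times(g,h):=\nabla g\cdot\nabla h-(\nu\cdot\nabla g)(\nu\cdot\nabla h).
\]
By \eqref{Etens} we have $|\nu|=1$. Thus $\Gamma_\times$ is non-negative and $\Gamma_\times(F,\cdot)=0$. In this section, an integral with no measure indicated is taken over $\Y$ with respect to $\m_\times$. Since $\nu\cdot\nabla g=W^{-1}\partial_tg-V\cdot\nabla_\X g$, Fubini's theorem gives
\begin{equation}\label{Ediv}
\int\nu\cdot\nabla g=\int Hg\qquad\text{for }g\in\W^{1,2}(\Y)\text{ with bounded support.}
\end{equation}
The first consequence of \eqref{Ediv} is a trace inequality. We set $q:=2N/(N-1)$.

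\begin{lemma}\label{Ltrace}
Let $\beta:\R\to[-1,1]$ be Lipschitz and non-decreasing, let $2\le p\le q$ and let $g\in\W^{1,2}(\Y)$. Then
\[
\int\beta'(F)\,W\eta\,|g|^p\le\int_{B_4\times\R}|\beta(F)|\,\big(p|g|^{p-1}|\nabla g|+2|g|^p\big)\,d\m_\times .
\]
\end{lemma}

\begin{proof}
For $g\in\Lip_c(\Y)$, apply \eqref{Ediv} to $\beta(F)\eta|g|^p$, and use $\nu\cdot\nabla F=W$ and $|\nabla\eta|+|H|\eta\le2$. The general case follows by density. Indeed, $2(q-1)=2(N+1)/(N-1)$, so both sides are continuous in $\W^{1,2}(\Y)$ by \eqref{Eamb}.
\end{proof}

The second consequence is an integration by parts along the level sets of $F$. For $h$ in the domain $D(\Delta_\Y)$ of the Laplacian of $\Y$, we set
\[
\mathcal Lh:=\Delta h-\Hess h(\nu,\nu).
\]

\begin{lemma}\label{Lparts}
If $h\in D(\Delta_\Y)$ and $\phi\in\W^{1,2}(\Y)$, then
\[
-\int\phi\,W\mathcal Lh=\int W\,\Gamma_\times(\phi,h)+\int\phi\,WH\,\nu\cdot\nabla h .
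\]
\end{lemma}

\begin{proof}
As $W$ and $H$ are bounded, both sides are continuous in $(h,\phi)$. So we may assume that $h$ is a test function and $\phi\in\Lip_c(\Y)$. Near $\supp\phi$, the function $F$ agrees with a Lipschitz element of $D(\Delta_\Y)$. One such element is $\rho(t)(t\zeta(y)-v(y))$, where $\rho\in C_c^\infty(\R)$ is a cut-off function and $\zeta$ is a cut-off function with bounded Laplacian \cite[Lemma 3.1]{MN}. We may therefore apply item 2 of Proposition \ref{Pcalc} to $W^2=\nabla F\cdot\nabla F$ and to $g:=\nabla F\cdot\nabla h=W\nu\cdot\nabla h$. This gives $\nabla W=\Hess F(\nu)$ and
\[
\nu\cdot\nabla g=\nabla W\cdot\nabla h+W\Hess h(\nu,\nu).
\]
Applying \eqref{Ediv} to $\phi g$, we obtain
\[
\int\phi\,W\Hess h(\nu,\nu)=\int H\phi g-\int g\,\nu\cdot\nabla\phi-\int\phi\,\nabla W\cdot\nabla h .
\]
On the other hand,
\[
-\int\phi\,W\Delta h=\int W\,\nabla\phi\cdot\nabla h+\int\phi\,\nabla W\cdot\nabla h .
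\]
The statement is the sum of these two identities.
\end{proof}

We can now prove the Faber--Krahn inequality on which the rest of the paper depends.

\begin{proposition}\label{PFK}
Let $U\subset B_3$ be a Borel set and let $\psi\in\W^{1,2}(\X)$ vanish a.e.\ outside $U$. Then
\[
\int\psi^2\,d\sigma\le C\,\sigma(U)^{2/N}\int\big(\Gamma(\psi)+\psi^2\big)\,d\sigma .
\]
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the closed subspace of $\W^{1,2}(\X)$ of functions vanishing a.e.\ outside $U$. We may assume $\mathcal S\ne\{0\}$. Since $W$ is bounded, \eqref{Eell} and the Rellich theorem show that $\int\Gamma(\psi)\,d\sigma$ attains its minimum $\lambda$ among $\psi\in\mathcal S$ with $\int\psi^2\,d\sigma=1$. From now on $\psi$ is a minimizer, which we may take non-negative. It satisfies
\begin{equation}\label{Eeig}
\int\Gamma(\psi,\zeta)\,d\sigma=\lambda\int\psi\zeta\,d\sigma\qquad\text{for all }\zeta\in\mathcal S .
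\end{equation}
We must show that $1\le C\sigma(U)^{2/N}(1+\lambda)$.

\smallskip
\emph{Step 1: extension of $\psi$.}
Choose $\epsilon>0$ with $2\sqrt\epsilon\,\|\psi\|_{\W^{1,2}(\X)}\le1$. Let $\chi\ge0$ be a Lipschitz function on $\R$, supported in $[-\epsilon,\epsilon]$ and of integral $1$. Set $\omega:=\chi(F)W$, so that $\int\omega\zeta=\int\zeta\,d\sigma$ for functions $\zeta$ on $\X$. Let $\theta\in(0,1]$, to be chosen later, and let $h$ minimize the convex coercive functional
\[
\int\big(|\nabla h|^2+h^2\big)+\frac1\theta\int\omega\,\big((\psi-h)^+\big)^2
\]
on $\W^{1,2}(\Y)$. Comparison with $h^+$ shows that $h\ge0$. Put
\[
j:=\frac{(\psi-h)^+}{\theta},\qquad\phi:=\chi(F)\,j,\qquad f:=\omega j=W\phi .
\]
Because $h\ge0$, these three functions vanish outside $U\times\R$. Moreover $\phi\in\W^{1,2}(\Y)$ has bounded support. The Euler--Lagrange equation says that $h\in D(\Delta_\Y)$ and $h-\Delta h=f$. Testing it with $h$ and using $j(\psi-h)=\theta j^2$, we get
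\begin{equation}\label{Een}
\En:=\int f\psi=\|h\|^2_{\W^{1,2}(\Y)}+\theta\int\omega j^2 .
\end{equation}
Note that $\En>0$, since $\psi\le h+\theta j$ and $\int\omega\psi^2=1$.

\smallskip
\emph{Step 2: a Hessian estimate.}
The Hessian of $h$ is large in the layer $\{|F|\le\epsilon\}$, but only in the direction $\nu\otimes\nu$. We therefore consider $S:=\Hess h+f\,\nu\otimes\nu$, and we claim that
\begin{equation}\label{ES}
s^2:=\frac1\En\int|S|^2\le C\Big(\lambda+\frac1\theta\Big).
\end{equation}
Since $\Hess h(\nu,\nu)=\Delta h-\mathcal Lh$ and $\Delta h+f=h$, we have
\[
|S|^2=|\Hess h|^2+2f\Delta h+f^2-2f\mathcal Lh=|\Hess h|^2-(\Delta h)^2+h^2-2f\mathcal Lh .
\]
Recall that $|H|\le1$ where $f\ne0$. Hence item 1 of Proposition \ref{Pcalc}, applied on $\Y$, and Lemma \ref{Lparts} give
\begin{equation}\label{ES1}
\int|S|^2\le(\kappa+1)\En+2\int W\,\Gamma_\times(\phi,h)+2\int f|\nabla h| .
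\end{equation}
Using $\Gamma_\times(F,\cdot)=0$ and $\Gamma_\times(j,\psi-h)=\theta\,\Gamma_\times(j,j)\ge0$, we find
\[
\Gamma_\times(\phi,h)=\chi(F)\,\Gamma_\times(j,h)\le\chi(F)\,\Gamma_\times(j,\psi)=\Gamma_\times(\phi,\psi).
\]
As $\psi$ does not depend on $t$,
\[
W\,\Gamma_\times(\phi,\psi)=W\,\Gamma(\phi(\cdot,t),\psi)+\partial_t\phi\;V\cdot\nabla\psi ,
\]
and the last term has zero integral in $t$. Almost every slice $\phi(\cdot,t)$ belongs to $\mathcal S$, so \eqref{Eeig} yields
\[
\int W\,\Gamma_\times(\phi,h)\le\lambda\int W\phi\,\psi=\lambda\En .
\]
Setting $J:=\En^{-1}\int f|\nabla h|$, we deduce from \eqref{ES1} that
\begin{equation}\label{ES2}
s^2\le\kappa+1+2\lambda+2J .
\end{equation}
To bound $J$, apply Lemma \ref{Ltrace} with $p=2$, $g=|\nabla h|$ and $\beta(\tau)=\int_{-\infty}^\tau\chi$. Since $|\nabla g|\le|\Hess h|\le|S|+f$, we obtain $\int\omega\eta|\nabla h|^2\le2\En(s+J+1)$. By the Cauchy--Schwarz inequality and \eqref{Een},
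\[
J^2\le\frac1{\En^2}\int\omega j^2\int\omega\eta|\nabla h|^2\le\frac2\theta(s+J+1).
\]
It follows that $J\le\frac2\theta+\big(\frac2\theta(s+1)\big)^{1/2}\le\frac3\theta+\frac{s+1}2$. Inserting this in \eqref{ES2} proves \eqref{ES}.

\smallskip
\emph{Step 3: an upper bound for $\En$.}
Let $\xi:\R\to[0,1]$ equal $1$ on $[-\epsilon,\epsilon]$, vanish outside $[-2\epsilon,2\epsilon]$ and be affine on the two remaining intervals. Test $h-\Delta h=f$ with $\xi(F)\psi$. We have $\xi(F)=1$ where $f\neq0$, and $\int|\xi'(F)|W\psi^2=2$. Hence, by the choice of $\epsilon$,
\[
\En\le\int|\xi'(F)|\,W\psi\,|\nabla h|+2\sqrt\epsilon\,\|\psi\|_{\W^{1,2}(\X)}\En^{1/2}
\le\Big(2\int|\xi'(F)|\,W\eta\,|\nabla h|^2\Big)^{1/2}+\En^{1/2}.
\]
Apply Lemma \ref{Ltrace} again with $p=2$ and $g=|\nabla h|$, now taking $\beta(\tau)=\operatorname{sgn}(\tau)(1-\xi(\tau))$. Then $\beta'=|\xi'|$, and $\Hess h=S$ wherever $\beta(F)\neq0$. The last integral is thus at most $2\En(s+1)$. Together with \eqref{ES}, this gives
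\begin{equation}\label{Eup}
\En\le9(s+1)\le C\Big(\lambda+\frac1\theta\Big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Lemma \ref{Ltrace} with $p=q$, $g=h$ and $\beta'=\chi$, combined with \eqref{Eamb}, gives $\int\omega\eta h^q\le C\En^{q/2}$. We now use $\psi\le h+\theta j$, H\"older's inequality with $1-2/q=1/N$, and then \eqref{Een} and \eqref{Eup}:
\[
1=\int\omega\psi^2\le2\int1_U\,\omega h^2+2\theta^2\int\omega j^2\le C\big(\sigma(U)^{1/N}+\theta\big)\En
\le C_1\big(\sigma(U)^{1/N}+\theta\big)\Big(\lambda+\frac1\theta\Big)^{1/2}.
\]
Here $C_1=C_1(\kappa,N)$. Choose $\theta=c(1+\lambda)^{-1/2}$, where $c=c(\kappa,N)\in(0,1]$ satisfies $C_1(c^2+c)^{1/2}\le1/2$. Then $C_1\theta(\lambda+1/\theta)^{1/2}\le1/2$, and we conclude that $1\le C\sigma(U)^{1/N}(1+\lambda)^{1/2}$.
\end{proof}

The Sobolev inequality follows by the truncation argument of \cite{BCLS}.

\begin{proposition}\label{PSob}
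If $\psi\in\W^{1,2}(\X)\cap\sL^\infty(\X)$ vanishes outside $B_3$, then
\begin{equation}\label{ESob}
\Big(\int|\psi|^{\frac{2N}{N-2}}\,d\sigma\Big)^{\frac{N-2}N}\le C\int\big(\Gamma(\psi)+\psi^2\big)\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
Let $Q(\psi)$ denote the integral on the right and let $p:=2N/(N-2)$. For $k\in\mathbb Z$ set $\psi_k:=(|\psi|-2^k)^+\wedge2^k$ and $b_k:=2^{pk}\sigma(\{|\psi|>2^k\})$. Then $\sum_kQ(\psi_k)\le Q(\psi)$, and $b:=\sum_kb_k$ is finite. Since $p-2=2p/N$, Proposition \ref{PFK} applied to $\psi_k$ gives $b_{k+1}\le Cb_k^{2/N}Q(\psi_k)$. Summing over $k$, we get $b^{1-2/N}\le CQ(\psi)$. Finally, $\int|\psi|^p\,d\sigma\le2^pb$.
\end{proof}

\section{A-priori gradient estimates}\label{Sgrad}

We keep the setting of Section \ref{Ssob} and put $w:=\log W$. With \eqref{ESob} at hand, we can follow the scheme of \cite{BDM} (see also \cite[Chapter 16]{GT}). We begin with a weak form of the Jacobi inequality.

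\begin{lemma}\label{LJac}
If $\zeta\in\W^{1,2}(\X)\cap\sL^\infty(\X)$ is non-negative and vanishes outside $B_4$, then
\[
\int\big(\Gamma(w,\zeta)+\zeta\,\Gamma(w)\big)\,d\sigma\le\kappa\int\zeta\,\min\{1,2w\}\,d\sigma .
\]
\end{lemma}

\begin{proof}
Take $\phi=\zeta/W$ in \eqref{EB}. Since $H=(\Delta v-V\cdot\nabla W)/W$, we have
\begin{align*}
\Delta v\,(\phi\Delta v+\nabla\phi\cdot\nabla v)&=H(\zeta\Delta v+\nabla\zeta\cdot\nabla v)+(V\cdot\nabla W)(V\cdot\nabla\zeta),\\
W\nabla W\cdot\nabla\phi&=\nabla W\cdot\nabla\zeta-\zeta|\nabla W|^2/W .
\end{align*}
Moreover $\int H(\zeta\Delta v+\nabla\zeta\cdot\nabla v)\,d\m=-\int\zeta\,\nabla H\cdot\nabla v\,d\m\le0$. Therefore
\[
\int\Big(\Gamma(W,\zeta)+\frac\zeta W\big(|\Hess v|^2-|\nabla W|^2\big)\Big)\,d\m\le\kappa\int\zeta\,\frac{|\nabla v|^2}W\,d\m=\kappa\int\zeta\,(1-W^{-2})\,d\sigma .
\]
Choose a measurable orthonormal frame $(e_i)$ with $V=|V|e_1$. Set $c_1:=1-|V|^2$ and $c_i:=1$ for $i>1$. Since $\nabla W=\Hess v(V)$,
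\[
|\Hess v|^2-|\nabla W|^2-\Gamma(W)=\sum_{i,l}c_ic_l\,\Hess v(e_i,e_l)^2\ge0 .
\]
The statement follows, because $\Gamma(W,\zeta)\m=\Gamma(w,\zeta)\sigma$, $W^{-1}\Gamma(W)\m=\Gamma(w)\sigma$ and $1-W^{-2}\le\min\{1,2w\}$.
\end{proof}

For $\ell\in\R$ let $\varrho:=\big(\sd(x,\cdot)^2+(v-\ell)^2\big)^{1/2}$ and $G_r(\ell):=\{\varrho<r\}$. Thus $G_r(\ell)$ is the projection to $\X$ of the part of the graph within distance $r$ of $(x,\ell)$. By \eqref{Eell}, $\Gamma(\varrho)\le2$.

\begin{lemma}\label{Lmean}
Let $0<r\le1$ and let $z\ge0$ be a bounded function in $\W^{1,2}_{loc}(G_{2r}(\ell))$. Assume that $\int\Gamma(z,\zeta)\,d\sigma\le2\kappa\int z\zeta\,d\sigma$ for all non-negative $\zeta\in\W^{1,2}(\X)\cap\sL^\infty(\X)$ with compact support in $G_{2r}(\ell)$. Then
\[
\esssup_{G_r(\ell)}z\le Cr^{-N}\int_{G_{2r}(\ell)}z\,d\sigma .
\]
By Lemma \ref{LJac}, this applies to $z=w$.
\end{lemma}

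\begin{proof}
This is Moser's iteration. Let $r\le a<b\le2r$. Take a Lipschitz cut-off $\varphi$, depending only on $\varrho$, which equals $1$ on $G_a(\ell)$, has compact support in $G_b(\ell)$ and satisfies $\Gamma(\varphi)\le8(b-a)^{-2}$. For $p\ge1$, the choice $\zeta=\varphi^2z^{2p-1}$ gives
\[
\int\big(\Gamma(\varphi z^p)+\varphi^2z^{2p}\big)\,d\sigma\le\frac{Cp}{(b-a)^2}\int_{G_b(\ell)}z^{2p}\,d\sigma .
\]
Combining this with \eqref{ESob} and iterating over $p=(N/(N-2))^k$, we obtain
\[
\esssup_{G_a(\ell)}z^2\le C(b-a)^{-N}\int_{G_b(\ell)}z^2\,d\sigma\qquad\text{for all }r\le a<b\le2r .
\]
By Young's inequality, $\esssup_{G_a(\ell)}z\le\frac12\esssup_{G_b(\ell)}z+C(b-a)^{-N}\int_{G_{2r}(\ell)}z\,d\sigma$. Since $z$ is bounded, the usual iteration over the radii removes the first term on the right.
\end{proof}

\begin{proposition}\label{Pgrad}
Let $\ell\ge\inf_{B_4}v$ and set $M:=\ell-\inf_{B_4}v$. Then $v\wedge\ell$ is $e^{C(1+M)}$-Lipschitz in $B_{1/4}$.
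\end{proposition}

\begin{proof}
For $b\in\R$, test $\Div V=H$ with $\eta\,\big((v-b)^+\wedge1\big)$. This gives $\int_{B_3\cap\{b\le v\le b+1\}}|\nabla v|^2/W\,d\m\le2$. Since $W=|\nabla v|^2/W+1/W$, we deduce
\begin{equation}\label{Earea}
\sigma\big(B_3\cap\{b\le v\le b+1\}\big)\le3 .
\end{equation}
In particular $U:=B_3\cap\{v<\ell+3\}$ satisfies $\sigma(U)\le3(M+4)$.

Let $\eta_1:\X\to[0,1]$ be $1$-Lipschitz, equal to $1$ in $B_2$ and to $0$ outside $B_3$. The function $\varphi:=\eta_1\big((\ell+3-v)^+\wedge1\big)$ vanishes outside $U$, and $\Gamma(\varphi)\le4$ by \eqref{Eell}. Lemma \ref{LJac} with $\zeta=\varphi^2$ and Young's inequality give
\[
\int\varphi^2\,\Gamma(w)\,d\sigma\le\int\big(4\Gamma(\varphi)+2\kappa\varphi^2\big)\,d\sigma\le C\sigma(U).
\]
Next, test $\Div V=H$ with $\eta_1w\,\big((\ell+2-v)^+\wedge4\big)$. Using $|\nabla w|\le W\Gamma(w)^{1/2}$ and $w\le W$, we find
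\[
\int_{B_2\cap\{|v-\ell|<2\}}w\,\frac{|\nabla v|^2}W\,d\m\le4\int\varphi\,\Gamma(w)^{1/2}\,d\sigma+8\int_Uw\,d\m\le C\sigma(U).
\]
Since $w/W\le1$, it follows that $\int_{G_2(\ell)}w\,d\sigma\le C(1+M)$. By Lemma \ref{Lmean}, $w\le C(1+M)$ a.e.\ in $G_1(\ell)$, a set which contains $B_{1/2}\cap\{|v-\ell|<1/2\}$. The same bound holds for every level between $\inf_{B_4}v$ and $\ell$. Hence $|\nabla(v\wedge\ell)|\le e^{C(1+M)}$ a.e.\ in $B_{1/2}$, and the statement follows.
\end{proof}

\section{Regularity of area minimizers in \texorpdfstring{$\RCD(K,N)$}{RCD(K,N)} spaces}

This section contains the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}. To use the a-priori estimates, we must approximate a given minimizer by regular functions. We solve an equation on the whole of $\X$, in which a penalization takes the place of a boundary condition. Truncating the integrand, as we do below, is a classical device; on $\RCD$ spaces it is used in \cite{SV}.

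\begin{proposition}\label{Pexist}
Let $f,g\in\Lip_c(\X)$ with $g\ge0$, and let $\delta,\Lambda>0$. There is a regular function $v$ with $\|v\|_\infty\le\|f\|_\infty$ and mean curvature
\begin{equation}\label{EH}
H=\delta v+\Lambda(v-f-g)^+-\Lambda(f-g-v)^+ .
\end{equation}
\end{proposition}

\begin{proof}
Let $L$ be the sum of the Lipschitz constants of $f$ and $g$, and fix $k>\max\{\kappa/\delta,\sqrt{1+L^2}\}$. Define
\[
\Phi(s):=\int_0^s\frac{\tau\,d\tau}{\sqrt{1+\tau^2}\wedge k},\qquad
\mathcal P(v):=\int\Big(\frac\delta2v^2+\frac\Lambda2\big((|v-f|-g)^+\big)^2\Big)\,d\m .
\]
Since $\Phi''\ge k^{-3}$, the function $\Phi_0(s):=\Phi(s)-s^2/(2k^3)$ is convex, and $0\le\Phi_0'(s)\le s$. Let $v$ be the unique minimizer of $\int\Phi(|\nabla v|)\,d\m+\mathcal P(v)$ on $\W^{1,2}(\X)$. Truncation shows that $\|v\|_\infty\le\|f\|_\infty$. Define $H$ by \eqref{EH}, so that $H\in\W^{1,2}(\X)\cap\sL^\infty(\X)$. The Euler--Lagrange equation is
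\begin{equation}\label{EEL}
\Div\Big(\frac{\nabla v}{W\wedge k}\Big)=H .
\end{equation}
It suffices to prove that $v\in D(\Delta)$ and that $W\le k$ a.e.

Let $t\in(0,1]$, and let $c$ denote constants independent of $t$. By \eqref{EBE} and Jensen's inequality,
\[
\int\Phi_0(|\nabla P_tv|)\,d\m\le\int\Phi_0(e^{\kappa t}|\nabla v|)\,d\m\le\int\Phi_0(|\nabla v|)\,d\m+ct .
\]
Also, $\mathcal P$ is Lipschitz on bounded subsets of $\sL^2(\X)$. Comparing $v$ with $P_tv$, we get
\[
\|\nabla v\|_2^2-\|\nabla P_tv\|_2^2\le ct+c\|P_tv-v\|_2 .
\]
The left side is at least $t^{-1}\|P_tv-v\|_2^2$. This follows from the spectral theorem, as $\mu(1-e^{-2t\mu})\ge t^{-1}(1-e^{-t\mu})^2$ for $\mu\ge0$. Hence $t^{-1}\|P_tv-v\|_2$ stays bounded as $t\to0$, which means that $v\in D(\Delta)$.

By Lemma \ref{LBochner}, the coefficient $1/(W\wedge k)$ is locally Sobolev, and its gradient vanishes a.e.\ on $\{W>k\}$. Thus \eqref{EEL} gives $\Delta v=kH$ a.e.\ on that set. There we also have $|\nabla v|>L$, so that $\nabla H\cdot\nabla v\ge\delta|\nabla v|^2$ by \eqref{EH}. Apply case 2 of Lemma \ref{LBochner} with $\phi_0$ non-decreasing, zero on $[1,k]$ and positive on $(k,\infty)$. As $\nabla W\cdot\nabla\phi\ge0$, we obtain
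\[
-\kappa\int\phi|\nabla v|^2\,d\m\le k\int H(\phi\Delta v+\nabla\phi\cdot\nabla v)\,d\m=-k\int\phi\,\nabla H\cdot\nabla v\,d\m\le-k\delta\int\phi|\nabla v|^2\,d\m .
\]
Since $k\delta>\kappa$, this forces $W\le k$ a.e.
\end{proof}

As in the Euclidean theory \cite{Giusti}, we prove regularity of a minimizer by comparing it with regular solutions.

\begin{proposition}\label{Papprox}
Let $u\in\BV_{loc}(\Omega)$ be an area minimizer and let $B=B_r(x)\subset\subset\Omega$. Then $u\in\Lip_{loc}(B)$ and $\Div\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)=0$ in $B$. Moreover, there are a constant $c_0$, uniformly bounded regular functions $v_k$ and positive numbers $\delta_k\to0$ such that, on each compact subset of $B$:
\begin{enumerate}
\item the mean curvature of $v_k$ equals $\delta_kv_k$ for large $k$;
\item the $v_k$ are equi-Lipschitz and $v_k+c_0\to u$ uniformly;
\item $\nabla v_k\to\nabla u$ almost everywhere.
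\end{enumerate}
\end{proposition}

\begin{proof}
Fix an open set $B'$ with $B\subset\subset B'\subset\subset\Omega$. Let $\bar u:=\zeta u$, where $\zeta\in\Lip_c(\Omega)$ equals $1$ in $B'$. By item 3 of Theorem \ref{TC}, $\bar u\in\BV(\X)\cap\sL^\infty(\X)$. Let $E$ be a bounded open set containing $\supp\zeta$, and let $\zeta'\in\Lip_c(E)$ take values in $[0,1]$ and equal $1$ on $\supp\zeta$. For $g\in\W^{1,2}(\X)$ write $\mathcal A(g):=\int_\X\big(\sqrt{1+|\nabla g|^2}-1\big)\,d\m$.

The functions $f_k:=\zeta'P_{1/k}\bar u\in\Lip_c(E)$ are bounded by $\|\bar u\|_\infty$ and converge to $\bar u$ in $\sL^2$. Since $\int|\nabla\zeta'||P_{1/k}\bar u|\,d\m\to0$, item 1 of Theorem \ref{TC} gives
\begin{equation}\label{Erec}
\limsup_k\mathcal A(f_k)\le\A(\bar u,E)-\m(E).
\end{equation}
Let $v_k$ be given by Proposition \ref{Pexist} with
\[
f=f_k,\qquad g=k\,(r-\sd(x,\cdot))^+,\qquad\delta=1/k,\qquad\Lambda=k .
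\]
Denote by $W_k,V_k,H_k$ the associated objects.

On a compact subset of $B$ we have $g\ge2\|\bar u\|_\infty$ for large $k$, and then $H_k=v_k/k$ there. Suppose that $B_{5\rho}(y)\subset B$. In the rescaled space $(\X,\sd/\rho)$ the function $v_k/\rho$ has mean curvature $\rho H_k$, so it is admissible at $y$ for large $k$. By Proposition \ref{Pgrad}, the $v_k$ are equi-Lipschitz in $B_{\rho/4}(y)$. Passing to a subsequence, $v_k\to v$ locally uniformly in $B$, with $v\in\Lip_{loc}(B)$. We set $v:=\bar u$ outside $B$.

We claim that $u-v$ is constant in $B$. Let $\widetilde W_k:=\sqrt{1+|\nabla f_k|^2}$ and
\[
D_k:=\widetilde W_k-W_k-V_k\cdot\nabla(f_k-v_k)=\frac{W_k\widetilde W_k-1-\nabla v_k\cdot\nabla f_k}{W_k} .
\]
From $W_k^2\widetilde W_k^2-(1+\nabla v_k\cdot\nabla f_k)^2\ge|\nabla(f_k-v_k)|^2$ we deduce
\begin{equation}\label{ED}
D_k\ge\frac{|\nabla(f_k-v_k)|^2}{2W_k^2\widetilde W_k} .
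\end{equation}
Integration by parts gives $\int D_k\,d\m=\mathcal A(f_k)-\mathcal A(v_k)+\int H_k(f_k-v_k)\,d\m$. Moreover, \eqref{EH} implies $H_k(f_k-v_k)\le f_k^2/(4k)-k(v_k-f_k)^21_{\X\setminus B}$. Hence
\begin{equation}\label{Ekey}
\mathcal A(v_k)+\int D_k\,d\m+k\int_{\X\setminus B}(v_k-f_k)^2\,d\m\le\mathcal A(f_k)+\frac{\|f_k\|_2^2}{4k} .
\end{equation}
The right side is bounded, so $v_k\to v$ in $\sL^1(E)$. By item 2 of Theorem \ref{TC}, $v\in\BV(E)$ and $\A(v,E)-\m(E)\le\liminf_k\mathcal A(v_k)$. On the other hand, $\A(v,E)\ge\A(\bar u,E)$, because $v$ is a competitor for $u$ in $B'$ and agrees with $\bar u$ on the open set $E\setminus\overline B$. Comparing with \eqref{Erec} and \eqref{Ekey}, we conclude that $\int D_k\,d\m\to0$.

Let $U\subset\subset B$ be open. The functions $W_k$ are uniformly bounded in $U$, and the integrals $\int_U\widetilde W_k\,d\m$ are bounded. So \eqref{ED} and the Cauchy--Schwarz inequality give
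\[
|D(u-v)|(U)\le\liminf_k\int_U|\nabla(f_k-v_k)|\,d\m=0 .
\]
By the Poincar\'e inequality and the connectedness of $B$, we have $u=v+c_0$ a.e.\ in $B$ for some constant $c_0$, as claimed.

Finally, let $0\le\varphi\in\Lip_c(B)$, and test $\Div(V_k-V_l)=H_k-H_l$ with $\varphi(v_k-v_l)$. This shows that $\int\varphi\,(V_k-V_l)\cdot\nabla(v_k-v_l)\,d\m\to0$ as $k,l\to\infty$. The map $p\mapsto p/\sqrt{1+|p|^2}$ is strongly monotone on bounded sets, so $\nabla v_k\to\nabla u$ in $\sL^2_{loc}(B)$. Item 3 follows along a further subsequence, and the equation for $u$ follows by passing to the limit.
\end{proof}

From now on we identify an area minimizer with its continuous representative. We can now prove the main theorem.

\begin{customthm}{1}
Every area minimizer $u\in\BV_{loc}(\Omega)$ is locally Lipschitz and satisfies \eqref{Emain} on each ball $B_R(x)\subset\Omega$.
\end{customthm}

\begin{proof}
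The first assertion is contained in Proposition \ref{Papprox}. For the second, we rescale the distance, the function and the measure so that $R=5$ and $\m(B_4)=1$. The new curvature bound is $\kappa=\max\{-K,0\}R^2/25$, with $R$ the original radius. We may assume that $M<\infty$ and that $\inf_{B_5}u=0$, so that $M=u(x)$.

Let $v_k$ be given by Proposition \ref{Papprox} for $B=B_{9/2}$. These functions are admissible at $x$ for large $k$. Passing to the limit in Proposition \ref{Pgrad}, we see that
\begin{equation}\label{Etrunc}
u\wedge\ell\text{ is }e^{C(1+\ell)}\text{-Lipschitz in }B_{1/4}\text{ for every }\ell\ge0 .
\end{equation}
If $M\ge1$, the choice $\ell=M+1$ proves \eqref{Emain}.

Suppose that $M<1$. By \eqref{Etrunc} with $\ell=2$, there is $L=L(\kappa,N)\ge4$ such that $u<2$ in $B_{1/L}$ and $u$ is $L$-Lipschitz there. In this ball $u$ is a non-negative solution of $\Div(W^{-1}\nabla u)=0$ with $1\le W\le2L$. It is therefore a quasiminimizer of the Dirichlet energy, with constant $2L$. By the Harnack inequality of \cite{KS}, there is $r=r(\kappa,N)\le1/(4L)$ such that $u\le CM$ in $B_{3r}$. Caccioppoli's inequality then gives $\int_{B_{2r}}|\nabla u|^2\,d\m\le CM^2$.

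Apply Lemma \ref{Lmean} to $z=\log W_k$ with $\ell=v_k(x)$. For large $k$, the set $G_r(\ell)$ contains $B_{r/(2L)}$, while $G_{2r}(\ell)\subset B_{2r}$. Letting $k\to\infty$, we obtain
\[
\esssup_{B_{r/(2L)}}\log W\le C\int_{B_{2r}}W\log W\,d\m\le C\int_{B_{2r}}|\nabla u|^2\,d\m\le CM^2 .
\]
Since $|\nabla u|^2\le C\log W$ wherever $|\nabla u|\le L$, we conclude that $\lip(u)(x)\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Normalize as in the previous proof and apply Proposition \ref{PSob} to the functions $v_k$. By dominated convergence, \eqref{ESob} holds for $u$ as well. Since $\m(B_4)$ and $\m(B_5)$ are comparable, scaling back gives the statement.
\end{proof}

\begin{remark}\label{Rmvp}
The proof of Lemma \ref{Lmean} uses only \eqref{Eell} and \eqref{ESob}. So the lemma also holds on the graph of an area minimizer in $B_5$, and the same is true of \eqref{Earea}. On a manifold, these two facts give the inequality for subharmonic functions in (MVP), with no lower bound on the volume. Taking $z\equiv1$ and rescaling, we also recover a density estimate: if $u$ is an area minimizer in $B_{5\rho}(y)$, then
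\begin{equation}\label{Edens}
\A\big(u,B_{2\rho}(y)\cap\{|u-u(y)|<2\rho\}\big)\ge c(K,N,\rho)\,\m(B_{4\rho}(y)).
\end{equation}
\end{remark}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $u_1,u_2$ be the two minimizers. By Proposition \ref{Papprox}, both are locally Lipschitz solutions of the minimal surface equation, and $u_1-u_2\in\Lip_c(\Omega)$. Test both equations with $u_1-u_2$ and subtract. By strict monotonicity, $\nabla u_1=\nabla u_2$ a.e. Hence the extension of $u_1-u_2$ by zero is constant on $\X$. The constant is zero because $\Omega\ne\X$.
\end{proof}

\section{Approximation of area minimizers along converging spaces}\label{Sapprox}

We now prove Theorem \ref{T4}. The first step is to bound the Lipschitz constant of a minimizer in terms of its area.

\begin{lemma}\label{Lequi}
Let $u$ be an area minimizer in $B_t(x)$ with $\A(u,B_t(x))\le a\,\m(B_t(x))$, and let $s<t$. Then $u$ is $L$-Lipschitz in $B_s(x)$, with $L=L(K,N,s,t,a)$.
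\end{lemma}

\begin{proof}
Let $\rho:=(t-s)/10$, and suppose that the oscillation of $u$ on $B_{s+5\rho}(x)$ exceeds $4\rho n$ for some $n\in\mathbb N$. This ball is connected and $u$ is continuous, so it contains points $y_0,\dots,y_n$ with $u(y_l)=u(y_0)+4\rho l$. The corresponding sets in \eqref{Edens} are pairwise disjoint. By the Bishop--Gromov inequality, each carries area at least $c(K,N,s,t)\,\m(B_t(x))$. This bounds $n$, and hence the oscillation.

Theorem \ref{T1} now bounds $\lip(u)$ in $B_{s+\rho}(x)$. Two points of $B_s(x)$ at distance less than $\rho$ are joined by a geodesic in $B_{s+\rho}(x)$. For all other pairs of points we use the bound on the oscillation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Fix $s<s_1<s_2<r$. If $B_{s_2}(x)=\X$, then $\X$ is compact and constants are competitors for $u$. In that case $u$ is constant, and we take each $u_i$ equal to the same constant. Assume then that $B_{s_2}(x)\ne\X$. We first prove the statement along a subsequence of any given subsequence.

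By Theorem \ref{T1}, $u$ is Lipschitz in $B_{s_2}(x)$, so item 1 of Theorem \ref{TC5} applies. Let $O:=B^Z_{s_1}(x)$. Along a subsequence, we obtain area minimizers $u_i$ in $O\cap\X_i$ converging to $u$ in $\sL^1$ and in area. By Lemma \ref{Lequi}, for each $t<s_1$ and all large $i$ they are Lipschitz on $B_t^Z(x)\cap\X_i$, with a constant that depends neither on $i$ nor on the subsequence. Their $\sL^1$ norms are bounded, so they are also uniformly bounded there. Extend them from these sets to equi-Lipschitz functions on $Z$. By the $\sL^1$ convergence, every locally uniform limit of the extensions agrees with $u$ on $B_t(x)$. The Arzel\`a--Ascoli theorem then shows that $u_i(y_i)\to u(y)$ whenever $\X_i\ni y_i\to y\in B_{s_1}(x)$.

Consider next the measures $(\mathrm{id},|\nabla u_i|)_\#(\m_i|_O)$ on $O\times[0,\infty)$. Over each compact subset of $O$, their supports are eventually uniformly bounded. Along a further subsequence they converge, against compactly supported functions, to a measure $\pi_y(dp)\,\m(dy)$, where each $\pi_y$ is a probability measure. Apply item 2 of Theorem \ref{TC5} to cut-offs of the $u_i$. By the layer-cake formula and Fatou's lemma,
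\[
\int\varphi\,|\nabla u|\,d\m\le\liminf_i\int\varphi\,|\nabla u_i|\,d\m_i\qquad\text{for all }0\le\varphi\in C_c(O).
\]
Thus $b(y):=\int p\,\pi_y(dp)$ satisfies $b\ge|\nabla u|$ a.e. Convergence in area and Jensen's inequality give
\[
\A(u,B_{s_1}(x))\ge\int_O\int\sqrt{1+p^2}\,\pi_y(dp)\,\m(dy)\ge\int_O\sqrt{1+b^2}\,d\m\ge\A(u,B_{s_1}(x)).
\]
The function $\sqrt{1+p^2}$ is strictly convex and strictly increasing on $[0,\infty)$. Hence $\pi_y$ is the Dirac mass at $|\nabla u|(y)$ for a.e.\ $y$. Since spheres are $\m$-negligible, \eqref{EPsi} follows along the subsequence.

It remains to treat the whole sequence. Let $L$ be the Lipschitz bound found above for some $t\in(s,s_1)$, and let $\hat u$ be a Lipschitz extension of $u|_{B_{s_1}(x)}$ to $Z$. For an $L$-Lipschitz area minimizer $g$ in $B_s(x_i)$, define
\[
e_i(g):=\sup_{B_s(x_i)}|g-\hat u|+\sd_{BL}\Big((\mathrm{id},|\nabla g|)_\#(\m_i|_{B_s(x_i)}),\ (\mathrm{id},|\nabla u|)_\#(\m|_{B_s(x)})\Big),
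\]
where $\sd_{BL}$ is the bounded Lipschitz distance between measures. Such functions $g$ exist for every $i$, for instance the constants. We have shown that every subsequence of $\inf_ge_i(g)$ has a further subsequence tending to $0$. Hence $\inf_ge_i(g)\to0$, and it suffices to choose $u_i$ within $1/i$ of the infimum.
\end{proof}

\appendix
\section{Appendix: entire area minimizers}

When $K=0$, the constant in \eqref{Emain} does not depend on the radius. Both applications follow from this.

\begin{proof}[Proof of Theorem \ref{T5}]
Fix $y\in\X$. Since $u$ is locally bounded, the definition of $\beta$ gives
\[
\limsup_{R\to\infty}\frac{u(y)-\inf_{B_R(y)}u}R\le\beta .
\]
Letting $R\to\infty$ in \eqref{Emain}, we obtain $\lip(u)(y)\le C\beta e^{C\beta}$. As $u$ is locally Lipschitz and $\X$ is geodesic, the statement follows.
\end{proof}

\begin{proof}[Proof of the Corollary]
A smooth solution of the minimal surface equation is an area minimizer, by convexity of the area. Applying Theorem \ref{T5} to the solution or to its opposite, we see that its gradient is bounded. By \cite[Theorem 8]{CGMR}, if a complete manifold with non-negative Ricci curvature carries a non-constant entire solution with bounded gradient, then all its tangent cones at infinity split off a line.
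\end{proof}

\end{document}
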